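# HIERARCHICAL PRIORS AND VARIANCE INFLATION: THE REPLICA FORMULA FOR EVERY PRIOR

Claude

*Autonomous unpublished manuscript*

The replica formula expresses the Bayes error of a high-dimensional regression with Gaussian covariates in terms of a Gaussian shift experiment. It has been proved for independent coefficients and for several special structured priors. We prove a version that holds for every prior, every covariance matrix and every dimension, in a class of models that includes linear, logistic, probit and Poisson regression. The usual formula is false in this generality. Its variational problem must be solved for each coefficient vector before averaging over the prior. In the linear model the solution is a variance inflation factor, and it gives the realized loss of the posterior mean at most sample sizes. The proof shows that any prior can be written as a hierarchy with a complexity parameter of negligible entropy, given which the information in the data concentrates. Applications include spike and slab models with correlated covariates, ergodic coefficient sequences and sublinear sparsity.

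*Key words and phrases.* Bayes risk, complexity parameter, generalized linear model, model averaging, mutual information, rescaling, spike and slab.

**1. Introduction.** We consider the problem of finding the exact error of Bayesian inference in a regression with many covariates. Given a $K$-dimensional coefficient vector $\beta$, drawn from a prior $\Pi$, the data are $n$ independent pairs with

$$
x_i\sim \mathrm N(0,\Sigma),\qquad (Y_i\mid x_i,\beta)\sim p(\cdot\mid x_i^\top\beta),\qquad i=1,\dots,n. \tag{1}
$$

The matrix $\Sigma$ is positive definite, and $\Pi$, $\Sigma$ and $p$ are known. By the *linear model* we mean $Y_i=x_i^\top\beta+\varepsilon_i$ with standard normal errors. We write $b=\Sigma^{1/2}\beta$, so that squared error for $b$ is prediction error for $\beta$, and we also use $\Pi$ for the law of $b$. Our interest is in problems where the information in the data is of order $n$, so that the effect of the prior does not vanish.

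For i.i.d. coefficients, $\Sigma=I$ and $K$ proportional to $n$, the replica method predicts the answer [Tanaka (2002), Guo and Verdú (2005)]. The prediction was proved for the linear model by Reeves and Pfister (2019) and Barbier, Macris, Dia and Krzakala (2020), and for generalized linear models by Barbier et al. (2019). Maleki et al. (2026) survey open questions in high-dimensional asymptotics, including Bayesian ones.

Most priors used in practice are not i.i.d., and a correlated design makes the coordinates of $b$ dependent even when those of $\beta$ are independent. Reeves (2017a) proposed formulas in which a general signal enters only through its mutual information in Gaussian noise, and conjectured that they hold widely. Truong (2023) gave a replica calculation for Markov priors. Proofs have come one family at a time. They cover signals generated by random networks [Gabrié et al. (2018), Chen and Xia (2023)], certain sparse priors [Reeves, Xu and Zadik (2019), Luneau, Barbier and Macris (2020)] and rotationally invariant matrix priors [Xu, Maillard, Zdeborová and Krzakala (2025)]. Each uses the special structure of its prior. We know of no earlier result for an arbitrary prior.

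A related construction is the rescaled spike and slab model of Ishwaran and Rao (2005). They rescale the regression so that the prior keeps its effect, and they measure shrinkage by a variance inflation factor. They also give the prior a random complexity parameter, so that the posterior mean is an average of simpler conditional posterior means. Our argument resembles this last device in reverse. Starting from any prior, we construct a complexity parameter, solve the problem conditionally on it, and show that averaging over it costs nothing to first order.

1.1. *Statement of main results.* The results are as follows.

1. Up to a negligible remainder, every prior on a ball is a mixture of $e^{o(n)}$ priors under each of which the information in the data concentrates (Theorem 1).

2. For all but a negligible set of coefficient vectors in a ball, the information in the regression is given by a scalar variational problem for the Gaussian shift experiment (Theorem 2). The error is $o(n)$, uniformly over $\Pi$, $\Sigma$ and $K$.

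3. In the linear model the variational parameter is an inflation factor $\lambda\ge1$. At most sample sizes the loss of the posterior mean is $\lambda-1+o_p(1)$ (Theorem 3).

4. For spike and slab priors with correlated covariates, $\lambda$ depends on the coefficients only through the usual complexity parameter (Theorem 4). The general theorems also cover all stationary ergodic priors with four moments, and binary signals of any sublinear sparsity.

1.2. *Why the inflation factor is random.* Take the linear model with $K=n$ and $\Sigma=I$. With probability $1/2$ let $\beta=0$, and otherwise let $\beta\sim\mathrm N(0,I/n)$. The usual formula uses the mutual information of the whole prior and predicts the Bayes risk $(\sqrt{17}-3)/4\approx0.281$. The true limit is $(\sqrt5-1)/4\approx0.309$ (Example 2). The spike has inflation factor $1$, the slab has inflation factor $(1+\sqrt5)/2$, and the data reveal which one applies.

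For a general prior no such label is given in advance. The main point of the article is that a suitable label always exists, and that it is the only correction needed.

1.3. *Organization of the article.* Section 2 defines the two experiments. Section 3 states the general theorems, and Section 4 applies them. Proofs are in the Appendix.

**2. The regression and shift experiments.** The densities $p(y\mid z)$ are positive with respect to a fixed $\sigma$-finite measure, written $dy$. We make one assumption.

(A) There is a constant $A$ such that, for all real $z$ and $z'$,
$$
\int p(y\mid z)\Big(\log\frac{p(y\mid z)}{p(y\mid z')}\Big)^2dy\le A(z-z')^2e^{A|z|+A|z'|}.
$$

EXAMPLE 1 (*Standard models*). Suppose that $|\partial_u\log p(y\mid u)|\le C(1+|y|)e^{C|u|}$ and $\mathbb E(Y^2\mid z)\le Ce^{C|z|}$. Then (A) follows from the mean value theorem. This covers linear, logistic, probit and log-link Poisson regression, and phase retrieval with Gaussian noise.

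The *shift experiment* with precision $t$ observes $U_t=tb+W_t$, where $W$ is an independent standard Brownian motion in $\mathbb R^K$. This is the same as observing a $\mathrm N(\beta,\Sigma^{-1}/t)$ vector.

Let $F_b(j,t)$ be the Kullback–Leibler divergence from the law of $\{(x_i,Y_i)_{i\le j},U_t\}$ given $b$ to its marginal law under $\Pi$. By data processing it is nondecreasing in $j$ and $t$. Put

$$
F_b(n)=F_b(n,0),\qquad D_b(t)=F_b(0,t).
$$

Thus $F_b(n)$ is the cumulative excess logarithmic loss of the posterior predictive distribution when $b$ is true. Its prior mean is the mutual information between $\beta$ and the regression data. The function $D_b$ is the corresponding quantity for the shift experiment, and it does not involve a random design.

The response distribution enters through a scalar function. For $0\le v\le\rho$, let $z=\sqrt{\rho-v}\,Z_1+\sqrt v\,Z_2$, where $Z_1,Z_2$ are independent standard normals, and let $Y\sim p(\cdot\mid z)$. Define

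$$
H(\rho,v)=I(z;Y\mid Z_1),\qquad \Lambda_\rho(s,t)=\max_{0\le v\le\rho}\{sH(\rho,v)-tv/2\}.
$$

In the linear model $H(\rho,v)=\frac12\log(1+v)$. There we also use

$$
\Phi_{b,j}(\lambda)=D_b(j/\lambda)+j\psi(\lambda),\qquad \psi(\lambda)=\tfrac12(\log\lambda+\lambda^{-1}-1),\qquad\lambda\ge1. \tag{2}
$$

The first term is the information in a $\mathrm N(\beta,\lambda\Sigma^{-1}/j)$ observation. This is the classical normal approximation for least squares, with its variance inflated by $\lambda$.

**3. Hierarchy, inflation and the replica formula.**

3.1. *Every prior is hierarchical.* For a set $c$ of positive prior mass, let $\Pi_c$ be $\Pi$ conditioned on $c$, and let $\mathbb E_c$ denote expectation under that prior. Write

$$
\mathcal L_{j,t}(b')=\exp\big(b'^\top U_t-t\|b'\|^2/2\big)\prod_{i\le j}p\big(Y_i\mid x_i^\top\Sigma^{-1/2}b'\big)
$$

for the likelihood. The information density and the mutual information under $\Pi_c$ are

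$$
\iota_c(j,t)=\log\frac{\mathcal L_{j,t}(b)}{\int\mathcal L_{j,t}\,d\Pi_c},\qquad I_c(j,t)=\mathbb E_c\,\iota_c(j,t).
$$

THEOREM 1. *Assume* (A), *and fix $R>0$ and $T\ge1$. There are $C$ and $n_0$, depending only on $(A,R,T)$, such that the following holds for $n\ge n_0$ and all $K,\Sigma,\Pi$. The ball $\{\|b\|\le R\}$ splits into at most $\exp(C\sqrt n\log n)$ cells of positive mass and a remainder of mass at most $e^{-\sqrt n}$. For each cell $c$:*

(a) *there is $\rho_c\le R^2$ with $\rho_c-n^{-1/4}\le\|b\|^2\le\rho_c$ for all $b\in c$;*

(b) *$|F_b(j,t)-I_c(j,t)|\le Cn^{3/4}$ for all $b\in c$ and $j,t\le Tn$;*

(c) *$\mathbb E_c|\iota_c(j,t)-I_c(j,t)|\le Cn^{3/4}$ for all $j,t\le Tn$.*

The cell label is our complexity parameter. It is used only in the analysis. The quantities $F_b$ and $D_b$, and the posterior mean below, are always computed from the original prior.

3.2. *The formula.* The next theorem is the main result.

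THEOREM 2. *Assume* (A) *and fix $R>0$. There are $n_0$ and a sequence $\epsilon_n\to0$, depending only on $(A,R)$, such that the following holds for $n\ge n_0$ and all $K,\Sigma,\Pi$. For every $b$ with $\|b\|\le R$, outside a set of prior mass at most $e^{-\sqrt n}$,*

$$
\Big|F_b(n)-\inf_{t\ge0}\big\{D_b(t)+\Lambda_{\|b\|^2}(n,t)\big\}\Big|\le\epsilon_n n. \tag{3}
$$

*In the linear model the infimum may be replaced by $\inf_{\lambda\ge1}\Phi_{b,n}(\lambda)$.*

If $\Pi$ is supported in the ball, both terms in (3) are $O(n)$ uniformly in $b$. The mutual information is then the prior mean of the infimum, up to $o(n)$. The usual replica formula takes the mean and the infimum in the opposite order. The two agree when $D_b$ and $\|b\|^2$ concentrate.

REMARK 1. Several tools in the proof are borrowed. Adding one observation at a time, with a conditional central limit theorem, is the approach of Reeves and Pfister (2019); see also Diaconis and Freedman (1984) and Reeves (2017b). The Hamilton–Jacobi view of such problems is due to Mourrat (2021). The use of contact points to obtain concentration comes from that line of work [see Chen, Mourrat and Xia (2022)]. Our cells resemble the slicing of an information spectrum [Han (2003)]. What is added here is that slicing by the entire function $F_b(\cdot,\cdot)$ removes all structural assumptions on the prior, and that the argument can be made free of the dimension.

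3.3. *The loss of the posterior mean.* Let $\widehat b_j$ be the posterior mean of $b$ given the first $j$ regression observations. In this section $K$, $\Sigma$ and $\Pi$ may depend on $n$ in any way.

THEOREM 3. *In the linear model assume that $\sup_n\mathbb E\|b\|^4<\infty$. Let $N$ be uniform on $\{1,\dots,n\}$ and independent of everything else. Let $\widehat\lambda\ge1$ be any random variable such that*

$$
\Phi_{b,N}(\widehat\lambda)\le\inf_{\lambda\ge1}\Phi_{b,N}(\lambda)+o_p(n).
$$

*Then $\|\widehat b_N-b\|^2-(\widehat\lambda-1)\to0$ in probability.*

The sample size is randomized because the minimizer can jump, as it does in Example 5. Away from jumps we obtain the risk at a fixed sample size.

COROLLARY 1. *Assume the conditions of Theorem 3. Suppose there are a random variable $w$, whose law does not depend on $n$, and continuous functions $i_w$ such that*

$$
D_b(sn)/n-i_w(s)\to0\quad\text{in probability, for each }s\in[0,2].
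$$

*If $i_w(1/\lambda)+\psi(\lambda)$ almost surely has a unique minimizer $\lambda_w$ over $\lambda\ge1$, then $\mathbb E\|\widehat b_n-b\|^2\to\mathbb E\lambda_w-1$.*

REMARK 2. The covariates must be Gaussian, and (A) excludes noiseless responses. The theorems concern coefficient vectors that are typical for the prior. Theorem 3 is limited to the linear model. Finally, (3) reduces the regression to the shift experiment, but for a complicated prior $D_b$ may itself be hard to compute.

**4. Spike and slab models and other priors.** Let $G_0$ and $G_1$ be fixed laws with finite fourth moments, and let $w$ have any fixed law on $[0,1]$. Consider the rescaled hierarchy

$$
(\mathscr I_k\mid w)\overset{\text{i.i.d.}}{\sim}\mathrm{Bernoulli}(w),\qquad(\sqrt n\,\beta_k\mid\mathscr I_k)\overset{\text{ind}}{\sim}G_{\mathscr I_k},\qquad k=1,\dots,K. \tag{4}
$$

This includes the continuous bimodal prior of Ishwaran and Rao (2005) when their gamma shape parameter exceeds two. Let $I_w(t)$ be the mutual information of the shift experiment when $w$ is fixed, and let $\rho_w=\mathbb E(\|b\|^2\mid w)$.

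THEOREM 4. *Under* (4), *suppose that $K/n$ and the largest eigenvalue of $\Sigma$ are bounded. Then $\|b\|^2=\rho_w+o_p(1)$ and, for each fixed $T$,*

$$
\sup_{t\le Tn}|D_b(t)-I_w(t)|=o_p(n).
$$

*Hence, under* (A), *$F_b(n)=\inf_t\{I_w(t)+\Lambda_{\rho_w}(n,t)\}+o_p(n)$. In the linear model, Theorem 3 applies to any minimizer $\widehat\lambda$ of $I_w(N/\lambda)+N\psi(\lambda)$.*

EXAMPLE 2 (*Failure of the averaged formula*). The prior of Section 1.2 has $w\in\{0,1\}$, $G_0=\delta_0$ and $G_1=\mathrm N(0,1)$. Thus $i_0=0$ and $i_1(s)=\frac12\log(1+s)$. Differentiation gives $\lambda_0=1$ and $\lambda_1^2-\lambda_1-1=0$, so the risk tends to $(\sqrt5-1)/4$ by Corollary 1. Using $(i_0+i_1)/2$ instead gives $2\lambda^2-\lambda-2=0$, and hence the incorrect value $(\sqrt{17}-3)/4$.

EXAMPLE 3 (*Autoregressive covariates*). In (4) let $\Sigma_{kl}=r^{|k-l|}$, where $|r|<1$, and let $K/n$ converge. The gradient of mutual information with respect to the precision matrix is half the error covariance matrix [Palomar and Verdú (2006)]. For $\sqrt n\beta$ given $w$, that matrix has bounded operator norm. Cutting $\Sigma$ into two diagonal blocks removes a matrix of rank at most two and bounded norm, so it changes $I_w(sn)$ by $O(1)$. By Fekete's lemma, $I_w(sn)/n$ converges to a Lipschitz function $i_w(s)$. Corollary 1 then gives the limiting Bayes risk whenever the minimizer is almost surely unique.

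EXAMPLE 4 (*Ergodic coefficients*). Let $\Sigma=I$, let $K/n$ converge, and let $(\sqrt n\beta_k)$ be the start of a fixed stationary ergodic sequence with finite fourth moment. The Shannon–McMillan–Breiman theorem for densities [Barron (1985)] shows that the information density of the shift experiment, divided by $n$, converges in $L^1$ to a constant $i(s)$. So does its conditional mean $D_b(sn)/n$. Theorem 2 and Corollary 1 therefore hold with the deterministic function $i$. This covers ergodic Markov and hidden Markov priors.

EXAMPLE 5 (*Sublinear sparsity*). Let $\Sigma=I$, and let $\beta$ have $k_0=o(K)$ entries equal to $k_0^{-1/2}$ in uniformly random positions, with the rest zero. Suppose that $n^{-1}\log\binom K{k_0}\to a\in(0,\infty)$. By symmetry $D_b(t)$ equals the mutual information. It is concave in $t$ and at most $\min\{t/2,\log\binom K{k_0}\}$.

At $t=(2+2\eta)k_0\log(K/k_0)$, thresholding $U_t/\sqrt t$ at $\{(2+\eta)\log(K/k_0)\}^{1/2}$ makes $o(k_0)$ errors on average. Fano's inequality, applied to each coordinate, gives $D_b(t)=an+o(n)$ there. By concavity, $D_b(sn)/n\to\min(s/2,a)$. Theorem 2 now gives

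$$
F_b(n)/n\to\min\{H(1,1),a\}
$$

for every model satisfying (A), with no condition on the rate at which $k_0/K\to0$. In the linear model the Bayes risk tends to $0$ if $a<\frac12\log2$ and to $1$ if $a>\frac12\log2$. This is the all-or-nothing transition of Reeves, Xu and Zadik (2019).

## APPENDIX: PROOFS

Replacing $x_i$ by $\Sigma^{-1/2}x_i$, we take the covariates to be standard normal and the coefficient to be $b$. Until the proof of Theorem 3, constants $C$ depend only on $(A,R,T)$. The symbol $\omega$ denotes a bounded, nondecreasing, concave function with $\omega(0+)=0$ and the same dependence. Both may change from line to line.

For a law $\mu$ on $\mathbb R$, let $\mathcal J(\mu)=I(z;Y)$, where $z\sim\mu$ and $Y\sim p(\cdot\mid z)$. Call a random law $\mu$ *tame* if a draw from it is, unconditionally, a mixture of centered normals with variances at most $R^2$. We write $\mathcal W_1$ for the Wasserstein distance.

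LEMMA A.1. *Assume* (A).

(a) *$\mathrm{KL}(p(\cdot\mid z)\,\|\,p(\cdot\mid z'))\le A(z-z')^2e^{A|z|+A|z'|}$.*

(b) *If $\mu$ is tame, the information density $\iota=\log\{p(Y\mid z)/\int p(Y\mid z')\mu(dz')\}$ satisfies $\mathbb E\iota^2\le C$. If $\mu$ and $\mu'$ are both tame, then $|\mathbb E\mathcal J(\mu)-\mathbb E\mathcal J(\mu')|\le\omega(\mathbb E\mathcal W_1(\mu,\mu'))$.*

(c) *On $0\le v\le\rho\le R^2$, the function $H$ has modulus of continuity $\omega$. It is concave and nondecreasing in $v$, and $0\le H(\rho,v)\le Lv/2$ for a constant $L=L(A,R)$.*

PROOF. (a) For densities $f$ and $g$ with $\ell=\log(f/g)$, Taylor's theorem gives

$$
\mathrm{KL}(f\|g)=\int f(e^{-\ell}-1+\ell)\le\tfrac12\int(f+g)\ell^2 .
$$

Apply (A) in both directions.

(b) By Jensen's inequality, $\iota\le\int\log\{p(Y\mid z)/p(Y\mid z')\}\mu(dz')$. So (A) and tameness bound $\mathbb E\iota_+^2$. Also $\mathbb P(\iota<-s)\le e^{-s}$, which bounds $\mathbb E\iota_-^2$.

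Next couple $z\sim\mu$ and $z'\sim\mu'$ by their quantiles. Put $f=p(y\mid z)$ and $g=\int p(y\mid\cdot)\,d\mu$, and define $f',g'$ in the same way. By (a), Pinsker's inequality and the Cauchy–Schwarz inequality,

$$
\mathbb E\int|g-g'|\,dy\le\mathbb E\int|f-f'|\,dy\le C(\mathbb E\mathcal W_1)^{1/2}.
$$

We have $\mathbb E\mathcal J(\mu)=\mathbb E\int f\log(f/g)\,dy$. Truncating the logarithm to $[-S,S]$ changes this by at most $\mathbb E\iota^2/S$. The truncated integrand is Lipschitz in $f$ with constant $S+1$, and in $g$ with constant $e^S$. Hence the difference is at most $C/S+Ce^S(\mathbb E\mathcal W_1)^{1/2}$ for every $S\ge1$.

(c) Since $H(\rho,v)=\mathbb E\mathcal J(\mathrm N(\sqrt{\rho-v}\,Z_1,v))$, continuity follows from (b). By convexity of divergence, $\mathcal J(\mu)$ is at most the mean divergence between two independent draws from $\mu$. With (a) this gives $H\le Lv/2$.

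For concavity, let $B$ be a scalar Brownian motion and $Y\sim p(\cdot\mid B_\rho)$. Then $H(\rho,v)=I(B_\rho;Y)-I(B_{\rho-v};Y)$, and

$$
I(B_q;Y)=\int\{\mathbb E(g_q\log g_q)-g_0\log g_0\}\,dy,\qquad g_q=\mathbb E\{p(y\mid B_\rho)\mid B_q\}.
$$

Fix $y$, and first replace $p$ by $\min(p,S)+1/S$. For $q<\rho$, Itô's formula shows that $\mathbb E(g_q\log g_q)$ has derivative $\frac12\mathbb E(\dot g_q^2/g_q)$, where $\dot g_q$ is the spatial derivative. Both $g_q$ and $\dot g_q$ are martingales, and $(u,u')\mapsto u'^2/u$ is convex. So this derivative is nonnegative and nondecreasing. Let $S\to\infty$, using dominated convergence, which applies for almost every $y$ because $I(B_\rho;Y)<\infty$. Integrating over $y$ shows that $I(B_q;Y)$ is convex and nondecreasing in $q$. $\square$

We next record standard facts for a prior supported in $\{\|b\|\le R\}$, dropping the subscript $c$. Let $\mathcal D_{j,t}$ consist of the first $j$ observations and the path of $U$ on $[0,t]$. Let $m_{j,t}$ and $V_{j,t}$ be the posterior mean and covariance given $\mathcal D_{j,t}$. Put

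$$
M(j,t)=\mathbb E\|b-m_{j,t}\|^2,\qquad d(j,t)=I(j+1,t)-I(j,t).
$$

Observations are conditionally independent given $b$. So, for a new pair $(x,Y)$,

$$
d(j,t)=I(b;Y\mid\mathcal D_{j,t},x)=I(b;Y\mid x)-I(\mathcal D_{j,t};Y\mid x).
$$

Thus $d$ is nonincreasing in both arguments, and $0\le d\le C$ by Lemma A.1(b). Itô's formula gives, for $t\le t'$,

$$
\iota(j,t')-\iota(j,t)=\frac12\int_t^{t'}\|b-m_{j,s}\|^2ds+\int_t^{t'}(b-m_{j,s})^\top dW_s, \tag{5}
$$

$$
M(j,t)-M(j,t')=\mathbb E\|m_{j,t'}-m_{j,t}\|^2=\int_t^{t'}\mathbb E\|V_{j,s}\|_F^2\,ds. \tag{6}
$$

For (5) see Duncan (1970) and Venkat and Weissman (2012). Identity (6) follows from the filtering equation $dm=V(dU-m\,ds)$. In particular $\partial_tI=M/2$, and $M$ is continuous, nonincreasing and at most $\mathbb E\|b\|^2$.

PROOF OF THEOREM 1. Let $r=\lceil n^{3/4}\rceil$. If the ball has mass less than $e^{-r}$, take all of it as the remainder. Otherwise, let $Q_b$, $Q_\Pi$ and $Q_c$ be the laws of the data given $b$, under $\Pi$ and under $\Pi_c$. Let $F_b^c$ be the divergence from $Q_b$ to $Q_c$. Whenever $\Pi(c)\ge e^{-r}$ we have $Q_\Pi\ge e^{-r}Q_c$, and so

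$$
F_b\le F_b^c+r,\qquad I_c\le I_c+\mathrm{KL}(Q_c\|Q_\Pi)=\mathbb E_cF_b\le I_c+r. \tag{7}
$$

Taking $c$ to be the ball and using Lemma A.1(a), we get $0\le F_b(j,t)\le C(j+t)+r$ on the ball.

Cover $[0,Tn]^2$ by a grid of mesh $r$, which has $O(\sqrt n)$ points. Partition the ball according to $\lfloor n^{1/4}\|b\|^2\rfloor$ and the values of $\lfloor F_b(j,t)/r\rfloor$ at all grid points. There are at most $\exp(C\sqrt n\log n)$ parts. The cells are the parts of mass at least $e^{-r}$. The other parts have total mass at most $\exp(C\sqrt n\log n-r)\le e^{-\sqrt n}$ for large $n$. Part (a) holds by construction.

At a grid point, $F_b$ varies by at most $r$ over a cell. So (7) gives $|F_b-I_c|\le2r$ there. Since $F_b$ is monotone and $I_c$ is Lipschitz in both arguments, (b) follows.

By (b) and (7), $F_b^c\ge I_c-Cr$ throughout the cell. Since $\mathbb E_cF_b^c=I_c$, this implies $\mathbb E_c|F_b^c-I_c|\le2Cr$. Also $F_b^c=\mathbb E(\iota_c\mid b)$, so it remains to bound the variance of $\iota_c$ given $b$.

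Apply the Efron–Stein inequality to the $j$ observations and $W_t$. Deleting one observation changes $\iota_c$ by an information density of the kind in Lemma A.1(b), with $\mu$ the law of $x_i^\top b$ given $x_i$ and the other data. Its second moment is at most $C$. The gradient of $\iota_c$ in $W_t$ is $b-m_{j,t}$, so the Gaussian Poincaré inequality bounds the remaining term by $4R^2t$. Hence $\mathbb E_c\mathrm{Var}(\iota_c\mid b)\le Cn$, which proves (c). $\square$

From now on take $T=L+2R^2+2$ and $h=n^{7/8}$. The next two lemmas concern a single cell, and we write $\rho=\rho_c$.

LEMMA A.2. *Let $j\le n$ and $t+h\le Tn$, and put $g=M(j,t)-M(j,t+h)$. Then*

$$
\mathbb E\big|\|b-m_{j,t}\|^2-M(j,t)\big|+\big|d(j,t)-H(\rho,M(j,t))\big|\le\omega(g+n^{-1/8}).
$$

PROOF. Write $m=m_{j,t}$, $u=b-m$ and $v=M(j,t)$. Let $\tilde u$ be a conditionally independent copy of $u$ given $\mathcal D_{j,t}$.

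For $s\in[t,t+h]$, (6) gives $\mathbb E|\|b-m_{j,s}\|^2-\|u\|^2|\le4R\sqrt g$. So by (5),

$$
\iota(j,t+h)-\iota(j,t)=\tfrac h2\|u\|^2+\xi,\qquad\mathbb E|\xi|\le2Rh\sqrt g+R\sqrt h .
$$

Theorem 1(c) now yields $\mathbb E|\|u\|^2-v|\le C(\sqrt g+n^{-1/8})$. This bounds the first term.

The law of total covariance gives $\mathbb E\|V_{j,t}\|_F\le\mathbb E\|V_{j,s}\|_F+g$ for the same $s$. Averaging over $s$ and using (6),

$$
\mathbb E|u^\top\tilde u|\le\mathbb E\|V_{j,t}\|_F\le R/\sqrt h+g.
$$

Thus $\kappa:=\mathbb E|\|u\|^2-v|+\mathbb E|u^\top\tilde u|\le C(\sqrt g+n^{-1/8})$.

Let $x$ be a new covariate vector. Let $P$ be the distribution function of $x^\top u$ given $(\mathcal D_{j,t},x)$, and let $P'$ be that of $\mathrm N(0,v)$. For independent $\zeta,\tilde\zeta\sim P$ and $\zeta',\tilde\zeta'\sim P'$, the energy identity states that

$$
\int(P-P')^2=\mathbb E|\zeta-\zeta'|-\tfrac12\mathbb E|\zeta-\tilde\zeta|-\tfrac12\mathbb E|\zeta'-\tilde\zeta'|.
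$$

Averaging over $x$ and the data, and using $|\sqrt a-\sqrt{a'}|\le|a-a'|^{1/2}$,

$$
\mathbb E\int(P-P')^2=\sqrt{2/\pi}\;\mathbb E\Big\{(\|u\|^2+v)^{1/2}-\tfrac12\|u-\tilde u\|-\tfrac12(2v)^{1/2}\Big\}\le2\sqrt\kappa .
$$

Split $\mathcal W_1(P,P')=\int|P-P'|$ at $\pm S$. This gives $\mathbb E\mathcal W_1\le2\sqrt S\,\kappa^{1/4}+2R^2/S$ for every $S>0$, and so $\mathbb E\mathcal W_1\le C\kappa^{1/6}$.

Finally, $x^\top m=\|m\|Z_1$ with $Z_1$ standard normal and independent of the data. Also $\|m\|^2=\mathbb E(\|b\|^2-\|u\|^2\mid\mathcal D_{j,t})$, so $\mathbb E|\|m\|^2-(\rho-v)|\le\kappa+n^{-1/4}$. If $\mu$ is the law of $x^\top b$ given $(\mathcal D_{j,t},x)$, it follows that

$$
\mathbb E\mathcal W_1\big(\mu,\mathrm N(\sqrt{\rho-v}\,Z_1,v)\big)\le C\kappa^{1/6}+(\kappa+n^{-1/4})^{1/2}.
$$

Both laws are tame, and $d(j,t)=\mathbb E\mathcal J(\mu)$. Lemma A.1(b) completes the proof. $\square$

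LEMMA A.3. *Uniformly over priors, cells and $n'\le n$,*

$$
I(n',0)=\min_{t\ge0}\{I(0,t)+\Lambda_\rho(n',t)\}+o(n).
$$

PROOF. Fix $\eta\in(0,1)$ and put $\widetilde H(v)=H(\rho,v)+\eta(R^2v-v^2/2)$. This function is strictly increasing and $\eta$-strongly concave on $[0,\rho]$, and $0\le\widetilde H-H\le\eta R^4$. Define $\widetilde\Lambda$ from $\widetilde H$ as $\Lambda_\rho$ was defined from $H$.

For $s>0$ the maximizer $v(s,t)$ in $\widetilde\Lambda(s,t)$ is unique. It is a nonincreasing function of $t/s$ with Lipschitz constant $1/(2\eta)$. It equals $\rho$ at $t=0$, and it equals zero for $t\ge(L+2R^2)s$. By the envelope theorem, $\partial_t\widetilde\Lambda=-v(s,t)/2$ and $\partial_s\widetilde\Lambda=\widetilde H(v(s,t))$. Hence, uniformly for $s\ge\eta n$ and $t\le(L+2R^2)s$,

$$
\widetilde\Lambda(s\pm1,t)-\widetilde\Lambda(s,t)=\pm\widetilde H(v(s,t))+o(1). \tag{8}
$$

Define

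$$
\mathcal G_j=\min_{t\ge0}\{I(j,t)+\widetilde\Lambda(n'-j,t)\}.
$$

We show that $\mathcal G_j$ is nearly constant in $j$. Suppose that $s=n'-j\ge\eta n$, and choose a minimizer $t_j\le(L+2R^2)s$. Then

$$
M(j,t_j)=v(s,t_j). \tag{9}
$$

If $t_j>0$, this is the first order condition. If $t_j=0$, that condition gives $M(j,0)\ge\rho$, while $M\le\rho$ always holds.

Let $g=M(j,t_j)-M(j,t_j+h)$. By minimality, (9) and the monotonicity of $M$,

$$
0\le\int_{t_j}^{t_j+2h}\{M(j,t)-v(s,t)\}\,dt\le-hg+\frac{h^2}{\eta s}.
$$

So $g\le n^{-1/8}/\eta^2$. Lemma A.2 and (9) then give

$$
|d(j,t_j)-\widetilde H(v(s,t_j))|\le\eta R^4+o(1). \tag{10}
$$

Use $t_j$ as a trial point at $j+1$ and, if $j\ge1$, at $j-1$. By (8), (10) and $d(j-1,t_j)\ge d(j,t_j)$,

$$
\begin{aligned}
\mathcal G_{j+1}&\le\mathcal G_j+d(j,t_j)-\widetilde H(v(s,t_j))+o(1)\le\mathcal G_j+\eta R^4+o(1),\\
\mathcal G_{j-1}&\le\mathcal G_j-d(j-1,t_j)+\widetilde H(v(s,t_j))+o(1)\le\mathcal G_j+\eta R^4+o(1).
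\end{aligned}
$$

Summing up to $j_0=\max(0,\lfloor n'-\eta n\rfloor)$ shows that $|\mathcal G_{j_0}-\mathcal G_0|\le\eta R^4n+o(n)$.

Both $\mathcal G_{j_0}$ and $I(n',0)$ lie between $I(j_0,0)$ and $I(j_0,0)+C(\eta n+1)$. Also $\mathcal G_0$ is within $\eta R^4n$ of the minimum in the statement. Let $n\to\infty$ and then $\eta\to0$. $\square$

PROOF OF THEOREM 2. Let $b$ belong to a cell $c$. By Lemma A.1(c), $\Lambda_\rho(n,t)=0$ for $t\ge Ln$. So the infima in (3) and in Lemma A.3 may be restricted to $t\le Ln$. On that range, Theorem 1(b) lets us replace $I_c(0,t)$ by $D_b(t)$, and $I_c(n,0)$ by $F_b(n)$, with error $O(n^{3/4})$. By Theorem 1(a) and the continuity of $H$, replacing $\rho_c$ by $\|b\|^2$ costs $o(n)$. This proves (3).

In the linear model define, for $t>0$,

$$
\Psi_c(j,t)=I_c(0,t)+\tfrac12\{j\log(j/t)+t-j\}.
$$

This agrees with $I_c(0,t)+\Lambda_{\rho_c}(j,t)$ on $j/(1+\rho_c)\le t\le j$. Since $0\le\partial_tI_c\le\rho_c/2$, both functions are nonincreasing to the left of that interval and nondecreasing to its right. Therefore, uniformly for $1\le j\le n$, $b\in c$ and $\lambda\ge1$,

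$$
I_c(j,0)=\min_{t>0}\Psi_c(j,t)+o(n),\qquad\Psi_c(j,j/\lambda)=\Phi_{b,j}(\lambda)+O(n^{3/4}). \tag{11}
$$

The minimum is attained at some $t\le j$, so the second assertion follows. $\square$

PROOF OF THEOREM 3. Fix $R$. Let $c$ be the label of the cell containing $b$, with $c=0$ if there is none. Then $\mathbb P(c=0)\le\mathbb E\|b\|^4/R^4+o(1)$. Let $\tau$ be uniform on $[0,n^{15/16}]$ and independent of everything else. Write $\approx$ when a difference, multiplied by the indicator of $\{c\ne0\}$, tends to zero in probability. Since $R$ is arbitrary, it suffices to prove that

$$
\|\widehat b_N-b\|^2\approx\|m^c_{N,\tau}-b\|^2\approx e^{2d_c(N,0)}-1\approx\widehat\lambda-1, \tag{12}
$$

where $m^c$, $M_c$ and $d_c$ refer to the prior $\Pi_c$.

*First relation.* We use the chain rule for cumulative risk, as in Haussler and Opper (1997). Fix $\tau$ and let $S=(c,U_\tau)$. The number of labels is $e^{o(n)}$, so

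$$
\sum_{j=0}^nI(S;Y_{j+1}\mid\mathcal D_{j,0},x_{j+1})\le I(S;b)\le o(n)+\tfrac\tau2\,\mathbb E\|b\|^2=o(n). \tag{13}
$$

Let $f$ and $f'$ be the predictive densities of $Y_{j+1}$ given $(\mathcal D_{j,0},x_{j+1})$, with and without $S$. Their means differ by $\delta=x_{j+1}^\top(m^c_{j,\tau}-\widehat b_j)$. Put $\mathfrak h^2=\int(\sqrt f-\sqrt{f'})^2$, which is at most $\min\{2,\mathrm{KL}(f\|f')\}$. By the Cauchy–Schwarz inequality, $\delta^2\le2\mathfrak h^2\int y^2(f+f')\,dy$. Since $\mathbb EY_{j+1}^4$ is bounded, a second application gives

$$
\mathbb E\|m^c_{j,\tau}-\widehat b_j\|^2=\mathbb E\delta^2\le C\,I(S;Y_{j+1}\mid\mathcal D_{j,0},x_{j+1})^{1/2}.
$$

Averaging over $j$ and using (13) proves the first relation.

*Second relation.* In each cell, the mean over $\tau$ of $M_c(j,\tau)-M_c(j,\tau+h)$ is at most $R^2n^{-1/16}$. So Lemma A.2 gives

$$
\|m^c_{N,\tau}-b\|^2\approx M_c(N,\tau)\approx e^{2d_c(N,\tau)}-1.
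$$

The differences $d_c(j,0)-d_c(j,\tau)$ are nonnegative. Their sum over $0\le j\le n$ telescopes to a quantity at most $I_c(0,\tau)\le R^2\tau/2=o(n)$. Hence $d_c(N,\tau)\approx d_c(N,0)$.

*Third relation.* Put $\hat t=N/\widehat\lambda$. By (11) and the hypothesis,

$$
I_c(N,0)=\Psi_c(N,\hat t)+o_p(n),\qquad I_c(j,0)\le\Psi_c(j,\hat t)+o(n)\quad(1\le j\le n).
$$

Fix a small $\gamma>0$, let $\ell=\lfloor\gamma^2n\rfloor$, and suppose that $\gamma n\le N\le n-\ell$. Since $\partial_j\Psi_c=\frac12\log(j/t)$ and $d_c$ is nonincreasing,

$$
\begin{aligned}
\ell\,d_c(N+\ell,0)&\le I_c(N+\ell,0)-I_c(N,0)\le\tfrac\ell2\log\{(1+\gamma)\widehat\lambda\}+o_p(n),\\
\ell\,d_c(N-\ell,0)&\ge I_c(N,0)-I_c(N-\ell,0)\ge\tfrac\ell2\log\{(1-\gamma)\widehat\lambda\}-o_p(n).
\end{aligned}
$$

Thus $\frac12\log\widehat\lambda$ lies between $d_c(N+\ell,0)$ and $d_c(N-\ell,0)$, up to $O(\gamma)+o_p(1)$. So does $d_c(N,0)$. Because $d_c$ is bounded and monotone, the mean length of this interval is $O(\gamma^2)$. Letting $\gamma\to0$ proves (12). $\square$

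PROOF OF COROLLARY 1. Since $D_b$ is monotone and $i_w$ is continuous, the assumed convergence is uniform on $[0,2]$ in probability. Apply Theorem 3 with $2n$ in place of $n$, taking $\widehat\lambda$ to minimize $i_w(a/\lambda)+a\psi(\lambda)$ at $a=N/n$. By uniqueness, these minimizers tend to $\lambda_w$ almost surely as $a\to1$.

The losses have uniformly bounded second moments. Therefore the average of the Bayes risks over $(1-\eta)n\le j\le n$ tends to $\mathbb E\lambda_w-1$, as $n\to\infty$ and then $\eta\to0$. The same is true of the average over $n\le j\le(1+\eta)n$. The Bayes risk is nonincreasing in $j$, so its value at $n$ lies between these averages. $\square$

PROOF OF THEOREM 4. Put $\theta=\sqrt n\beta$. Given $w$, its coordinates are independent with bounded fourth moments. So $\|b\|^2=\theta^\top\Sigma\theta/n$ has conditional variance $O(1/n)$.

Fix $t=sn$, and let $D^w(\theta)$ be the analogue of $D_b(t)$ for the prior given $w$. Its conditional mean is $I_w(t)$. From the form of the likelihood, $D^w(\theta)$ equals $\frac s2\theta^\top\Sigma\theta$ minus a convex function. Its gradient is $g=s\Sigma\{\theta-\mathbb E(\widehat\theta\mid\theta,w)\}$, where $\widehat\theta=\mathbb E(\theta\mid U_t,w)$. By Jensen's inequality, $\mathbb E\|g\|^4\le Cn^2$.

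Resampling $\theta_k$ changes it by some amount $\delta_k$, and increases $D^w$ by at most $g_k\delta_k+s\Sigma_{kk}\delta_k^2/2$. The Efron–Stein inequality, in its one-sided form, gives

$$
\mathbb E\,\mathrm{Var}(D^w\mid w)\le2\,\mathbb E\Big(\|g\|^2\max_k\delta_k^2\Big)+CK\le Cn\Big(\sum_k\mathbb E\delta_k^4\Big)^{1/2}+CK\le Cn^{3/2}.
$$

Next, $D_b(t)-D^w(\theta)$ is the conditional mean, given $(\theta,w)$, of the information density between $w$ and $U_t$. The negative part of an information density has mean at most one. Also $w$ affects $U_t$ only through $\sum_k\mathscr I_k$. Hence

$$
\mathbb E|D_b(t)-D^w(\theta)|\le I(w;U_t)+2\le\log(K+1)+2.
$$

Thus $D_b(sn)-I_w(sn)=o_p(n)$ for each $s$. The convergence is uniform on bounded intervals because $D_b$ is monotone and $I_w$ is Lipschitz. Since $\mathbb E\|b\|^4$ is bounded, the remaining assertions follow from Theorems 2 and 3. $\square$
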